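\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{proposition}[theorem]{PROPOSITION}
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{example}[theorem]{EXAMPLE}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title[Rational Fourier multipliers]{Rational Fourier multipliers on $L^1$ and on the whole $L^p$ scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize, in any number of variables, the rational and semialgebraic functions which are Fourier transforms of finite measures, and those which are multipliers of $L^p$ for every $1<p<\infty$. For the second class it is enough to test the operator on Gaussians, and its norm then grows at most polynomially in $p$.
\end{abstract}
\maketitle

\section*{Introduction}

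Let $m$ be a bounded function on $\R^n$, $n\ge2$. We write $T_m$ for the operator which multiplies the Fourier transform by $m$, and $M_p$ for the algebra of those $m$ for which $T_m$ is bounded on $L^p$. Thus $M_p=M_{p'}$, and $M_1$ consists of the Fourier transforms of finite measures. If $m=Q/P$ is rational, membership in $M_p$ gives the a priori estimate $\|Q(D)u\|_p\le C\|P(D)u\|_p$.

In response to conjectures of Rivi\`ere and Strichartz, Kenig and Tomas \cite{KT1,KT2} showed that a bounded rational function may lie in no $M_p$ with $p\neq2$; see also \cite{Ru}. This leaves the problem of recognizing the rational multipliers. For $p=1$ it goes back to de Leeuw and Mirkil \cite{dLM}. On the torus it is the stability problem for recursive filters \cite{Go}, studied in two variables by Tsikh \cite{Ts}. We know of no published criterion covering all rational functions of three or more variables. We give one for $M_1$, and one for the intersection of the $M_p$, $1<p<\infty$.

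Throughout, \emph{subanalytic} means globally subanalytic; semialgebraic functions are subanalytic. A function is \emph{constructible} if it is a finite sum of products of subanalytic functions and logarithms of positive subanalytic functions. For complex functions these terms refer to the real and imaginary parts. We write $A\asymp B$ if $A\lesssim B\lesssim A$. A bounded function $f$ with compact support gives rise to:
\begin{itemize}
\item its kernel $\check f(x)=(2\pi)^{-n}\int f(\xi)e^{ix\cdot\xi}\,d\xi$;
\item its \emph{slab sums}, defined for $(x,c)\in\R^n\times\R$ by
\[
Sf(x,c)=\sum_{k=0}^{n+1}(-1)^k\binom{n+1}{k}\int_{k\le x\cdot\xi-c<k+1}f(\xi)\,d\xi ;
\]
\item their size $Vf(x)=\int_\R|Sf(x,c)|\,dc$.
\end{itemize}
When $f$ is subanalytic, $Sf$ is a finite combination of volumes and is constructible. In particular it does not oscillate. We fix the window $w(\xi)=(1-|\xi|^2)_+^n$.

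\begin{theorem}\label{one}
$(1)$ For a bounded subanalytic function $m$,
\[
\|m\|_{M_1}\asymp\sup_{R\ge1}\|S(w\cdot m(R\,\cdot))\|_{L^1(\R^{n+1})},
\]
the two sides being finite or infinite together. If $m$ has compact support, then $\|m\|_{M_1}\asymp\|Sm\|_1$. The constants are uniform in subanalytic families.

$(2)$ If $(m_z)_{z\in Z}$ is a subanalytic family of bounded functions in $M_1$, there are finitely many constructible functions $G_i$ on $Z$ with $\|m_z\|_{M_1}\asymp\sum_i|G_i(z)|$. For one parameter $z\to+\infty$, the norm is therefore eventually zero or of exact order $z^a(\log z)^b$, with $a\in\mathbb Q$ and $b\in\mathbb N$.
\end{theorem}

A \emph{Gaussian} is a function $u(x)=e^{i\eta\cdot x-Q(x)}$, where $\eta\in\R^n$ and $Q$ is a real positive definite quadratic form. We say that $m$ \emph{passes the Gaussian test in $L^r$} if $\|T_mu\|_r\le C\|u\|_r$ for all Gaussians $u$.

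\begin{theorem}\label{all}
For a bounded semialgebraic function $m$, the following are equivalent.
\begin{enumerate}
\item $m\in M_p$ for every $1<p<\infty$.
\item $m$ passes the Gaussian test in $L^r$ for every $1<r<2$.
\item There are $C,b$ such that, for all invertible affine maps $g$ and all $T\ge2$,
\[
\int_{|x|\le T}V(w\cdot m\circ g)(x)\,dx\le C(\log T)^b.
\]
\item There are $C,b$ such that $\|m\|_{M_p}\le Cp^b$ for $2\le p<\infty$.
\end{enumerate}
\end{theorem}

The test at a single exponent gives a range of $p$ which does not depend on the degree of $m$.

\begin{theorem}\label{single}
Let $n^2<q<\infty$. A bounded semialgebraic function which passes the Gaussian test in $L^{q'}$ belongs to $M_p$ for $2\le p<2q/n^2$.
\end{theorem}

We do not determine the exact range of $p$ for a general $m$; that question contains the Bochner--Riesz problem in every dimension. Nor do we claim a decision algorithm.

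\begin{corollary}\label{cor}
$(1)$ Consider the coefficients of the bounded rational functions $Q/P$, with $P,Q$ of bounded degree. Those for which $Q/P\in M_1$ form a set definable in the o-minimal structure $\R_{\mathrm{an},\exp}$, and so do those for which $Q/P$ satisfies the conditions of Theorem \ref{all}. In particular, both sets have finitely many connected components.

$(2)$ If $m$ satisfies the conditions of Theorem \ref{all}, then the spectrum of $T_m$ on $L^p$ is the essential range of $m$, for every $1<p<\infty$.
\end{corollary}

\begin{example}
Let $F$ be a rational function which is bounded on the torus $|z_1|=\dots=|z_n|=1$. The function $f(\xi)=w(\xi/4n)F(e^{i\xi_1},\dots,e^{i\xi_n})$ is subanalytic. By Wiener's localization principle and Theorem \ref{one}, the Fourier series of $F$ converges absolutely if and only if $Sf$ is integrable. No assumption on the zeros of the denominator is needed.
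\end{example}

The closest precedent for Theorem \ref{all} concerns radial multipliers. Heo, Nazarov and Seeger \cite{HNS} characterized them, in high dimensions and for a range of $p$, by testing on the dilates of one function. Concerning Theorem \ref{one}, the integrability and boundedness loci of constructible functions are described in \cite{CM2}. The integrability loci of Fourier transforms of subanalytic functions are described in \cite{CCMRS}, as zero sets of functions which may oscillate.

We use cell decomposition, semialgebraic choice and Puiseux expansions without further comment. Parametric integrals of subanalytic functions are constructible \cite{CM1}, and constructible functions are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM}. A \emph{Marcinkiewicz symbol} is a smooth function $\Phi$ on $(\R\setminus0)^N$ for which every $\eta^\alpha\partial^\alpha\Phi$ is bounded. Its $M_p$ norm is $O(p^C)$ for $p\ge2$, with a constant depending on finitely many of these bounds \cite{Gr}.

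The proofs run as follows. The slab sums have boundedly many intervals of monotonicity in $c$, which makes their norms comparable with those of the kernel. This use of o-minimality is the idea of the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}. Next, a weighted blow-up turns a Puiseux arc into a curve of finite type. The Gaussian test then controls the variation of $m$ between neighbouring arcs, and this reduces the problem to dyadic boxes in finitely many coordinate systems. Finally we sum over the boxes by interpolating between a power gain and a logarithmic loss, as Carbery and Seeger do in \cite{Ca,Se,CS}. The loss is only logarithmic because, up to an error $\delta$, a semialgebraic symbol has only $O((\log1/\delta)^C)$ different dyadic pieces.

\section{Subanalytic multipliers: the case $p=1$}

Here we prove Theorem \ref{one}. We first replace kernels by slab sums, and then evaluate the norms of the slab sums up to constants.

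\subsection{Slab sums and kernels}

\begin{lemma}\label{slab}
Let $f$ range over a subanalytic family of bounded functions with compact support, and let $1\le r<\infty$. Uniformly in the family,
\[
|\check f|\lesssim Vf,\qquad \|Vf\|_r\lesssim\|\check f\|_r .
\]
If $f$ is supported in the unit ball, then also $Vf(x)\lesssim\|f\|_\infty/|x|$.
\end{lemma}

\begin{proof}
Put $\psi_N=\sum_{k=0}^N(-1)^k\binom Nk\mathbf 1_{[k,k+1)}$ and $S_Nf(x,c)=\int f(\xi)\psi_N(x\cdot\xi-c)\,d\xi$. Then $S=S_{n+1}$ and $\hat\psi_N(\tau)=(1-e^{-i\tau})^{N+1}/(i\tau)$. The first inequality follows from
\[
\int Sf(x,c)e^{ic}\,dc=(2\pi)^n\hat\psi_{n+1}(1)\check f(x).
\]

For $x\ne0$, the function $S_nf(x,\cdot)$ is continuous with compact support. By o-minimality, its real and imaginary parts have a number of intervals of monotonicity bounded independently of $x$ and $f$. Since $Sf(x,c)=S_nf(x,c)-S_nf(x,c+1)$, we get
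\[
Vf(x)\le\operatorname{Var}S_nf(x,\cdot)\lesssim\sup_c|S_nf(x,c)| .
\]
The slabs have width $1/|x|$, which gives the last assertion. Plancherel's formula in the direction $x$ gives
\[
\sup_c|S_nf(x,c)|\lesssim\int|\hat\psi_n(\tau)|\,|\check f(\tau x)|\,d\tau .
\]
The $L^r$ norm of the right side is at most $\|\check f\|_r\int|\hat\psi_n(\tau)|\,|\tau|^{-n/r}d\tau$. This integral converges because $|\hat\psi_n(\tau)|\lesssim\min(|\tau|^n,|\tau|^{-1})$.
\end{proof}

\subsection{Norms of constructible functions}

Theorem \ref{one} $(2)$ rests on the next statement. The use of Noetherianity to isolate finitely many dominant terms follows \cite{CM2}.

\begin{proposition}\label{norms}
Let $F$ be constructible on $Z\times\R$. Let $N(z)$ be either $\int|F(z,y)|\,dy$ or $\sup_y|F(z,y)|$, and assume that $N(z)$ is finite for every $z$. Then $N\asymp\sum_i|G_i|$ for finitely many constructible functions $G_i$.
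\end{proposition}

By iteration, the same holds for finite suprema over several variables. It also holds for integrals over several variables when each $F(z,\cdot)$ is bounded with bounded support. We need two lemmas, in which $\rho$ is $1$ or $\infty$.

\begin{lemma}\label{exp}
Let $\nu$ range over a fixed finite set of integers, let the $P_\nu$ be polynomials of degree at most $K$, and let $I=(\alpha,\beta)$ have length at least $1$. With constants independent of $I$ and of the polynomials,
\[
\Big\|\sum_\nu e^{\nu v}P_\nu(v)\Big\|_{L^\rho(I)}\asymp\sum_\nu\|e^{\nu v}P_\nu(v)\|_{L^\rho(I)} .
\]
If $I$ is bounded, the term of index $\nu$ is comparable to
\[
e^{\nu\beta}\sum_k|P_\nu^{(k)}(\beta)|,\qquad
\sum_k|P_0^{(k)}(\alpha)|(\beta-\alpha)^{k+1/\rho},\qquad
e^{\nu\alpha}\sum_k|P_\nu^{(k)}(\alpha)|,
\]
for $\nu>0$, $\nu=0$ and $\nu<0$ respectively.
\end{lemma}

\begin{proof}
On $(0,1)$ the first assertion is the equivalence of two norms on a finite-dimensional space. Each summand of that space is invariant under translation, and $I$ is covered by unit subintervals with bounded overlap. The three formulas follow from Taylor expansion at the indicated endpoint and the same equivalence of norms, after rescaling $I$ if $\nu=0$.
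\end{proof}

When $\beta=\infty$, the formula for $\nu<0$ remains valid. The norm is then finite only if $P_\nu=0$ for $\nu\ge0$, except that $P_0$ may be a constant when $\rho=\infty$.

\begin{lemma}\label{bautin}
Let $X\subset\R^k$ be compact, and let $h_1,\dots,h_J$ be holomorphic near $X\times\{|u|\le1\}$. There are $\nu_0$ and $C$ such that every $h=\sum_j\gamma_jh_j(x,\cdot)$, with $\gamma\in\mathbb C^J$ and $x\in X$, satisfies
\[
\sup_{|u|\le1}|h(u)|\le C\max_{\nu\le\nu_0}|h^{(\nu)}(0)| .
\]
\end{lemma}

\begin{proof}
This is the classical argument with the Bautin ideal. We may assume $|\gamma|=1$ and, by compactness, work near one point $(\gamma,x)$. The Taylor coefficients $c_\nu$ of $h$ are holomorphic on a fixed neighbourhood of that point, and are $O(\kappa^\nu)$ there for some $\kappa<1$. The ideal of their germs is generated by some $c_0,\dots,c_{\nu_0}$. By Cartan's theorem \cite[\S6.3]{Ho}, on a suitable small polydisc every bounded element of this ideal is a combination of the generators, with coefficients bounded by a constant times its supremum. Hence $|c_\nu|\lesssim\kappa^\nu\max_{i\le\nu_0}|c_i|$ on that polydisc. We sum over $\nu$.
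\end{proof}

\begin{proof}[Proof of Proposition \ref{norms}]
We use the preparation theorem of Parusi\'nski and Lion--Rolin, in its form for constructible functions \cite[\S3]{CCMRS}. After a finite subanalytic partition of $Z$, the line is divided into finitely many points and open intervals which depend subanalytically on $z$. Each interval is parametrized by $y\mapsto\theta(z)\pm y^{\pm1}$, for $a(z)<y<b(z)$. Here $\theta$ and $a>0$ are subanalytic, and $b$ is subanalytic or identically $\infty$. In this parameter, $F$ is a finite sum of terms
\begin{equation}\label{prep}
G(z)\,y^\lambda(\log y)^k\,U\big(\phi(z),(a/y)^{1/d},(y/b)^{1/d}\big).
\end{equation}
In each term $G$ is constructible, $\lambda\in\frac1d\Z$, and $\phi$ is a bounded subanalytic map. The power series $U$ converges near the closure of the set of its arguments, the last of which is absent if $b=\infty$.

The points cause no difficulty, so we consider one interval. Put $y=e^{dv}$, and absorb the Jacobian into $F$ if $\rho=1$. We have to estimate the $L^\rho$ norm of $F$ on $I=(\alpha,\beta)$, where $\alpha=\frac1d\log a$ and $\beta=\frac1d\log b$.

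\smallskip
\noindent\emph{Long intervals.} The product of the last two arguments of $U$ is $e^{\alpha-\beta}$, which we add to $\phi$. Then $U$ is the sum of a series in $(\phi,e^{v-\beta})$ and a series in $(\phi,e^{\alpha-v})$. Both converge near the closed unit disc in their last variable. This gives an expansion
\[
F=\sum_{\nu\in\Z}e^{\nu v}P_\nu(v),
\]
where the $P_\nu$ have degree at most some $K$ and constructible coefficients.

Fix an integer $\nu_1$ larger than all the $|d\lambda|$. The terms with $\nu\ge\nu_1$ add up to $\sum_{k\le K}(v-\beta)^kh_k(e^{v-\beta})$, with each $h_k$ as in Lemma \ref{bautin}. Let $\nu_0\ge\nu_1$ be large enough for that lemma, and let $c^+$ be the largest modulus of the Taylor coefficients of order at most $\nu_0$ of the $h_k$. By Lemma \ref{bautin} and Schwarz's lemma, the sum $E^+$ of the terms with $\nu>\nu_0$ satisfies
\[
|E^+(v)|\lesssim c^+e^{(\nu_0+1/2)(v-\beta)} .
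\]
If $\beta=\infty$, then $E^+=c^+=0$. We define $E^-$ and $c^-$ in the same way at $\alpha$, with the same $\nu_0$, and put $F_0=F-E^+-E^-$.

Let $L\ge0$ and $I_L=(\alpha+L,\beta-L)$. If $\beta-\alpha\ge2L+1$, Lemma \ref{exp} and the preceding bound give, with constants independent of $L$,
\[
\|F_0\|_{L^\rho(I_L)}\gtrsim(1+L)^{-K}e^{-\nu_0L}(c^++c^-),\qquad
\|E^\pm\|_{L^\rho(I_L)}\lesssim e^{-(\nu_0+1/2)L}c^\pm .
\]
Taking $L=0$, we get $\|F\|_{L^\rho(I)}\lesssim\|F_0\|_{L^\rho(I)}$. Now fix $L$ large. For $\beta-\alpha\ge2L+1$ we get
\[
\|F\|_{L^\rho(I)}\ge\tfrac12\|F_0\|_{L^\rho(I_L)}\gtrsim\|F_0\|_{L^\rho(I)},
\]
where the last inequality comes from Lemma \ref{exp}. The same lemma expresses the norm of $F_0$ in the required form.

\smallskip
\noindent\emph{Short intervals.} The condition $\beta-\alpha<2L+1$ is subanalytic, and where it holds $\beta-\alpha$ is a bounded subanalytic function. We add it to $\phi$, cut $I$ into a fixed large number of equal parts, and parametrize each part affinely by $u\in(0,1)$. On each part, $F$ is a function $h$ as in Lemma \ref{bautin}, with constructible Taylor coefficients $c_\nu$.

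Let $c=\max_{\nu\le\nu_0}|c_\nu|$. Then $\|h\|_{L^\rho(0,1)}\lesssim c$. On $(0,\varepsilon)$, the Taylor polynomial of order $\nu_0$ has norm $\gtrsim c\,\varepsilon^{\nu_0+1/\rho}$, while the remainder has norm $\lesssim c\,\varepsilon^{\nu_0+1+1/\rho}$. A fixed small $\varepsilon$ gives $\|h\|_{L^\rho(0,1)}\gtrsim c$. This part of $I$ thus contributes a quantity comparable to $(\beta-\alpha)^{1/\rho}\sum_{\nu\le\nu_0}|c_\nu|$.
\end{proof}

We record another consequence of \eqref{prep}. If $G(z,T)$ is constructible, there is an integer $d$ such that, for each $z$, either $G(z,T)$ vanishes for large $T$ or
\begin{equation}\label{growth}
G(z,T)\sim c\,T^a(\log T)^b\quad(T\to\infty),\qquad c\ne0,\ a\in\tfrac1d\Z,\ b\in\mathbb N .
\end{equation}

\subsection{Proof of Theorem \ref{one}}

If $m$ has compact support, then $\|m\|_{M_1}=\|\check m\|_1$. In general,
\[
\|m\|_{M_1}\asymp\sup_{R\ge1}\|(w\cdot m(R\,\cdot))^\vee\|_1 .
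\]
One inequality holds because $\check w\in L^1$, and the other by weak compactness of bounded sets of measures. Lemma \ref{slab} now gives $(1)$.

For any subanalytic family of bounded functions, Proposition \ref{norms} gives
\begin{equation}\label{trunc}
\int_{|x|\le T}V(w\cdot m_z(R\,\cdot))(x)\,dx\asymp\sum_i|G_i(z,R,T)| .
\end{equation}
If every $m_z$ lies in $M_1$, we apply the proposition again, to the supremum over $R$ and $T$. Together with \eqref{growth}, this proves $(2)$. \qed

\section{Reduction to an orthant}

For $1<r<2$ we put $[m]_r=\sup_g\|(w\cdot m\circ g)^\vee\|_r$, where $g$ runs over the invertible affine maps. The $M_r$ norm is affine invariant, so $[hm]_r\le\|h\|_{M_r}[m]_r$.

\begin{lemma}\label{window}
The finiteness of $[m]_r$ is unchanged if $w$ is replaced by any nonzero Schwartz function. It is equivalent to the Gaussian test in $L^r$.
\end{lemma}

\begin{proof}
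Let $W$ be $w$ or a nonzero Schwartz function. It is smooth and does not vanish on some ball. A partition of unity along a fine lattice therefore writes any Schwartz function as $\sum_\nu\varphi_\nu W(\cdot-\nu)$, with $\sum_\nu\|\check\varphi_\nu\|_1<\infty$. Also $w=w\varphi$ for some $\varphi\in C_c^\infty$, and $\check w\in L^1$. Young's inequality gives the first assertion. The second is the case of the window $e^{-|\xi|^2}$, after an affine change of variable.
\end{proof}

In the rest of this section $m$ is bounded and semialgebraic, $n^2<q<\infty$, and $[m]_{q'}<\infty$. We set
\[
\sigma=\frac1n-\frac nq>0 ,
\]
and fix a dense open semialgebraic set $\Omega$ on which $m$ is continuous. For a finite set $A$ of nonzero affine functions, $\Omega_A$ is the part of $\Omega$ where none of them vanishes, and
\[
d_A(a,b)=\max_{\ell\in A}\Big|\frac{\ell(b)}{\ell(a)}-1\Big| .
\]

\subsection{Computation along arcs}

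\begin{lemma}\label{arcs}
Let $a(t),b(t)\in\Omega$ be given, for small $t>0$, by convergent semialgebraic Laurent series. Suppose that in some affine coordinates
\[
a_i(t)=t^{\omega_i}(1+O(t)),\qquad b_i(t)/a_i(t)=1+O(t^\kappa),
\]
where $\omega_1,\dots,\omega_n$ are distinct nonzero integers and $\kappa\ge1$ is an integer. Then $m(a(t))-m(b(t))=O(t^{\kappa\sigma})$.
\end{lemma}

\begin{proof}
Let $g_t=\operatorname{diag}(t^{\omega_i})$ and $\delta=t^\kappa$. For $s\in[1,2]$, consider the curves $\gamma_t(s)=g_t^{-1}a(st)$ and $\tilde\gamma_t(s)=g_t^{-1}b(st)$. Their difference is $O(\delta)$ in every $C^k$ norm. Both converge in $C^\infty$ to $\gamma(s)=(s^{\omega_1},\dots,s^{\omega_n})$. The derivatives of $\gamma$ of orders $1,\dots,n$ are linearly independent, because $\det(\omega_i^k)_{1\le i,k\le n}\ne0$.

Fix a nonzero $\chi\ge0$ in $C_c^\infty(1,2)$. Let $\mu_t$ be the difference of the images of $\chi(s)\,ds$ under $\gamma_t$ and $\tilde\gamma_t$. Van der Corput's lemma \cite[Ch.~VIII]{St} gives, uniformly for small $t$,
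\[
|\hat\mu_t(x)|\lesssim(1+|x|)^{-1/n}\min(1,\delta|x|) .
\]
To obtain the factor $\delta|x|$, differentiate along the segment joining the two curves: the resulting amplitude has $C^1$ norm $O(\delta|x|)$. Since $q>n^2$, it follows that $\|\hat\mu_t\|_q\lesssim\delta^\sigma$.

Take $\varphi\in C_c^\infty$ equal to $1$ near $\gamma([1,2])$. The function $f_t=\varphi\cdot m\circ g_t$ is continuous near the support of $\mu_t$. We apply Parseval's formula to its mollifications and pass to the limit. By Lemma \ref{window},
\[
\Big|\int\chi(s)\big(m(a(st))-m(b(st))\big)\,ds\Big|
=\Big|\int f_t\,d\mu_t\Big|\lesssim\|\check f_t\|_{q'}\|\hat\mu_t\|_q\lesssim t^{\kappa\sigma}.
\]
Unless it vanishes for small $t$, the function $m(a(t))-m(b(t))$ is asymptotic to $ct^\nu$ with $c\ne0$. The integral on the left is then asymptotic to $ct^\nu\int\chi(s)s^\nu ds$. Hence $\nu\ge\kappa\sigma$.
\end{proof}

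\subsection{Choice of an arrangement}

\begin{proposition}\label{holder}
There are a finite set $A$ and a constant $C$ such that $|m(a)-m(b)|\le C\,d_A(a,b)^\sigma$ for all $a,b\in\Omega_A$.
\end{proposition}

\begin{proof}
Suppose not. For each pair $i=(A,k)$ with $k\in\mathbb N$, choose $a_i,b_i\in\Omega_A$ with $|m(a_i)-m(b_i)|>k\,d_A(a_i,b_i)^\sigma$. These pairs form a directed set, and we take limits along an ultrafilter containing its tails.

Evaluation at $a_i$ is a linear form on the space of affine functions. After normalization, these forms have a nonzero limit. Choose $e_0$ outside its kernel, and repeat the construction inside the kernel. We obtain a basis $E=\{e_0,\dots,e_n\}$ with $e_{j+1}(a_i)/e_j(a_i)\to0$. Thus, for every $\eta>0$, there are $a,b\in\Omega_E$ with
\begin{equation}\label{bad}
|e_{j+1}(a)|\le\eta|e_j(a)|\quad(0\le j<n),\qquad d_E(a,b)^\sigma<\eta\,|m(a)-m(b)| .
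\end{equation}
These conditions are semialgebraic, so $a$ and $b$ can be chosen semialgebraically in $\eta$. After a substitution $\eta=t^N$, they are convergent Laurent series in $t$. As $m$ is bounded and $a\ne b$, we have $d_E(a,b)\asymp t^\kappa$ for an integer $\kappa\ge1$.

The orders in $t$ of the $e_j(a)$ increase strictly. A nonzero affine function $\ell$ therefore has, along $a$, the order of the first $e_j$ which occurs in it. Applied to $\ell=1$, this shows that some $e_j$ has order zero and can be replaced by $1$ in the basis. The other $n$ elements, multiplied by suitable constants, are coordinates as in Lemma \ref{arcs}. That lemma gives $|m(a)-m(b)|\lesssim d_E(a,b)^\sigma$, which contradicts \eqref{bad} as $t\to0$.
\end{proof}

\subsection{A rational partition of unity}

We may assume that the elements of $A$ are nonconstant and pairwise nonproportional, and that their linear parts span the dual of $\R^n$. Let $\mathcal A$ be the algebra of functions $\xi\mapsto\Phi((\ell(\xi))_{\ell\in A})$, where $\Phi$ is a Marcinkiewicz symbol. By de Leeuw's theorem \cite{dL}, restricting a continuous multiplier to an affine subspace does not increase its norm. Applying this to mollifications of $\Phi$, we see that $\mathcal A\subset M_p$ for $1<p<\infty$.

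Let $B$ run over the subsets of $A$ with $n$ elements whose linear parts have determinant $\det B\ne0$. Put
\[
W_B=\frac{|\det B|}{\prod_{\ell\in B}|\ell|},\qquad
\chi_B=\frac{W_B^2}{\sum_{B'}W_{B'}^2}.
\]
The $\chi_B$ are rational, belong to $\mathcal A$, and have sum $1$.

\begin{lemma}\label{partition}
For $a,b\in\Omega_A$ we have $|(\chi_Bm)(a)-(\chi_Bm)(b)|\lesssim d_B(a,b)^\sigma$.
\end{lemma}

\begin{proof}
We may suppose that $\delta=d_B(a,b)$ is small. Then $d_B(b,a)\le2\delta$, so we may also suppose that $\chi_B(a)\ge\chi_B(b)$. Let $\tau=\chi_B(a)^{1/2}$. If $\tau\le2n\delta$, both values of $\chi_Bm$ are $O(\delta^2)$.

Assume $\tau>2n\delta$. Write $B=\{x_1,\dots,x_n\}$, and let $\ell=c_0+\sum_ic_ix_i\in A$. If $c_i\neq0$, replacing $x_i$ by $\ell$ gives a set $B'$ with $W_{B'}=W_B|c_ix_i/\ell|$. Hence $\tau|c_ix_i(a)|\le|\ell(a)|$, and so $d_A(a,b)\le n\delta/\tau\le1/2$.

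Between $a$ and $b$, each $W_{B'}$ therefore changes by a factor $1+O(\delta/\tau)$, and so does $\chi_B$. By Proposition \ref{holder}, the difference to be estimated is $O(\tau^2(\delta/\tau)^\sigma)=O(\delta^\sigma)$.
\end{proof}

We multiply $\chi_Bm$ by the indicator of an orthant in the coordinates $B$; this indicator also lies in $\mathcal A$. In this way $m$ is, almost everywhere, a finite sum of functions $hm$ with $h\in\mathcal A$. We call them the \emph{orthant pieces} of $m$.

In suitable affine coordinates, each piece vanishes outside $(0,\infty)^n$. By Lemma \ref{partition}, it agrees almost everywhere on $(0,\infty)^n$ with a bounded semialgebraic function which is H\"older of order $\sigma$ in $(\log\xi_1,\dots,\log\xi_n)$. It passes every Gaussian test that $m$ passes.

\section{Semialgebraic multipliers: the case $1<p<\infty$}

We now prove Theorems \ref{all} and \ref{single} and their corollary. In the first two subsections $m$ is an orthant piece. For $t\in(0,\infty)^n$ we write $t\xi=(t_1\xi_1,\dots,t_n\xi_n)$, and for $j\in\Z^n$ we write $2^j=(2^{j_1},\dots,2^{j_n})$. The functions $m(t\,\cdot)$ are bounded in $C^\sigma(J)$, where $J=[1/2,2]^n$.

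\subsection{Counting the dyadic pieces}

\begin{lemma}\label{count}
For $0<\delta<1/2$, the set $\{m(2^j\cdot)\mid j\in\Z^n\}\subset C(J)$ is covered by $O((\log1/\delta)^C)$ balls of radius $\delta$ centred at its own elements.
\end{lemma}

\begin{proof}
On the orthant, $m$ satisfies an equation $\sum_{\alpha\in\Gamma}\xi^\alpha P_\alpha(m(\xi))=0$, with $\Gamma$ finite and nonempty and the $P_\alpha$ nonzero polynomials. Put $v_\alpha(t)=t^\alpha/\max_{\beta\in\Gamma}t^\beta$. Then $f=m(t\,\cdot)$ solves
\begin{equation}\label{root}
\sum_{\alpha\in\Gamma}v_\alpha\,\xi^\alpha P_\alpha(f(\xi))=0
\end{equation}
with $v=v(t)$.

For $v\ne0$, the number of continuous solutions of \eqref{root} on $J$ is at most some $M$ independent of $v$. Indeed, take the squarefree part of the polynomial, and remove from the interior of $J$ the zeros of its leading coefficient and of its discriminant with respect to $f$. What remains is dense and has boundedly many components. On each component there are boundedly many continuous roots.

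Consider the tuples $(t^0,\dots,t^M)$ for which the vectors $v(t^i)$ are within $\varepsilon$ of each other. Let $\eta(\varepsilon)$ be the supremum, over these tuples, of
\[
\min_{i\ne i'}\|m(t^i\cdot)-m(t^{i'}\cdot)\|_{C(J)} .
\]
Then $\eta(\varepsilon)\to0$ as $\varepsilon\to0$. Otherwise Ascoli's theorem would produce $M+1$ distinct continuous solutions of \eqref{root} for one vector $v$ with $\max_\alpha v_\alpha=1$. Since $\eta$ is semialgebraic, $\eta(\varepsilon)\lesssim\varepsilon^c$ for some $c>0$.

For $t=2^j$, the entries of $v(t)$ are powers of $2$. If we replace the entries smaller than $\varepsilon$ by $0$, at most $(2+\log_21/\varepsilon)^{|\Gamma|}$ vectors remain. The functions corresponding to one of these vectors are covered by $M$ closed balls of radius $\eta(\varepsilon)$ centred at such functions. We take for $\varepsilon$ a small multiple of $\delta^{1/c}$.
\end{proof}

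\subsection{Summation over the boxes}

Fix $\varphi\in C_c^\infty((1/2,2)^n)$ with $\sum_j\varphi(2^{-j}\xi)=1$ on the orthant. Fix $\theta\in C_c^\infty(1/4,4)$ equal to $1$ on $[1/2,2]$, and let $\Theta(\xi)=\prod_i\theta(\xi_i)$. Let $(\beta_k)_{k\ge0}$ be the usual smooth dyadic partition of unity, with $\beta_k$ supported in $|x|\le2^{k+1}$. We define
\[
K_{j,k}=\beta_k\cdot(\varphi\, m(2^j\cdot))^\vee,\qquad
m_k(\xi)=\sum_{j\in\Z^n}(\Theta\,\widehat{K_{j,k}})(2^{-j}\xi),
\]
and $D_k=1+\sup_j\|K_{j,k}\|_1$. Each $m_k$ is a Marcinkiewicz symbol. The H\"older bound gives
\begin{equation}\label{gain}
\|m_k\|_\infty\lesssim2^{-k\sigma},\qquad m=\sum_{k\ge0}m_k .
\end{equation}

\begin{proposition}\label{loss}
There is $C$ such that $\|m_k\|_{M_p}\le Cp^C(k+1)^CD_k$ for all $k\ge0$ and $2\le p<\infty$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{count} with $\delta=2^{-(k+1)n}$. Every $K_{j,k}$ is uniformly within $O(2^{-kn})$ of one of $O((k+1)^C)$ selected kernels. All of them are supported in $|x|\le2^{k+1}$. Hence
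\begin{equation}\label{majorant}
\int\sup_j|K_{j,k}(x)|\,dx\lesssim(k+1)^CD_k .
\end{equation}
Now $m_k=\int\mu_x\,dx$, where
\[
\mu_x(\xi)=\sum_jK_{j,k}(x)\,\Theta(2^{-j}\xi)\,e^{-ix\cdot2^{-j}\xi}.
\]
Restrict $j$ to one class modulo $5\Z^n$, so that the supports of the terms are separated. The sum is then the product of a Marcinkiewicz symbol, with bounds $O(\sup_j|K_{j,k}(x)|)$, and of the $n$ symbols in one variable
\[
\sum_l\theta(2^{-l}\xi_i)\,e^{-ix_i2^{-l}\xi_i},
\]
where $l$ runs over a class modulo $5$.

These symbols are bounded. The kernel $\kappa_l(u)=2^l\check\theta(2^lu-x_i)$ of the term of index $l$ satisfies
\[
\int_{|u|>2|y|}|\kappa_l(u-y)-\kappa_l(u)|\,du\lesssim\min\Big(2^l|y|,\,1,\,\frac{1+|x_i|}{2^l|y|}\Big).
\]
The sum over $l$ is $O(\log(2+|x_i|))$. By the Calder\'on--Zygmund theorem, each of these symbols has $M_p$ norm $O(p\log(2+|x_i|))$. Thus $\|\mu_x\|_{M_p}\lesssim p^C(k+1)^n\sup_j|K_{j,k}(x)|$, and we integrate using \eqref{majorant}.
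\end{proof}

\subsection{Proof of Theorem \ref{single}}

It suffices to treat an orthant piece. H\"older's inequality and Lemma \ref{window} give $D_k\lesssim2^{kn/q}$. We interpolate between \eqref{gain} on $L^2$ and Proposition \ref{loss} at a large exponent. For any $\vartheta$ with $1-2/p<\vartheta<1$, this gives
\[
\|m_k\|_{M_p}\lesssim(k+1)^C\,2^{k(\vartheta n/q-(1-\vartheta)\sigma)}
=(k+1)^C\,2^{k(\vartheta/n-\sigma)} .
\]
The series converges if $\vartheta<n\sigma=1-n^2/q$. Such a $\vartheta$ exists when $p<2q/n^2$. \qed

\subsection{Proof of Theorem \ref{all}}

The implications $(4)\Rightarrow(1)\Rightarrow(2)$ are clear. Write $f_g=w\cdot m\circ g$ and
\[
N(T)=\sup_g\int_{|x|\le T}Vf_g(x)\,dx .
\]

\noindent$(2)\Rightarrow(3)$. By Lemmas \ref{slab} and \ref{window}, $\|Vf_g\|_{q'}$ is bounded in $g$ for every $2<q<\infty$. Hence $N(T)=O(T^{n/q})$ for every such $q$. By Proposition \ref{norms} and \eqref{growth}, either $N=0$ or $N(T)\asymp T^a(\log T)^b$ for large $T$. In the second case $a\le0$.

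\smallskip
\noindent$(3)\Rightarrow(2)$. The kernels $\check f_g$ are uniformly bounded, and Lemma \ref{slab} gives $|\check f_g(x)|\lesssim Vf_g(x)\lesssim1/|x|$. Hence
\[
\int_{T/2\le|x|\le T}|\check f_g|^r\lesssim T^{1-r}(\log T)^b .
\]
Summing over dyadic $T$, we get $[m]_r<\infty$.

\smallskip
\noindent$(2)\Rightarrow(4)$. Fix one $q>n^2$ and decompose $m$ into orthant pieces. These satisfy $(2)$, hence $(3)$, so we may assume that $m$ is one of them. The function $\varphi$ is the product of a fixed dilate of $w$ and a function in $C_c^\infty$. Convolution with a Schwartz function preserves a bound $O((\log T)^b)$ for the $L^1$ norm on $|x|\le T$. Therefore $(3)$ and Lemma \ref{slab} give $D_k\lesssim(k+1)^b$.

We interpolate between $L^2$ and $L^{2p}$. The weight of the $L^2$ estimate is $1/(p-1)$, so
\[
\sum_k\|m_k\|_{M_p}\lesssim p^C\sum_k(k+1)^C\,2^{-k\sigma/(p-1)}\lesssim p^{C'} .
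\]
This proves $(4)$. \qed

\subsection{Proof of Corollary \ref{cor}}

$(1)$ The coefficients $z$ for which $Q/P$ is bounded form a semialgebraic set; we give $Q/P$ the value $0$ where $P$ vanishes. Membership in $M_1$ means that the right side of \eqref{trunc} is bounded in $R$ and $T$. This is a definable condition on $z$.

Likewise, Proposition \ref{norms} gives $N(T)\asymp\sum_i|G_i(z,T)|$ with constructible $G_i$. Let $d$ be as in \eqref{growth} for all the $G_i$. Condition $(3)$ of Theorem \ref{all} holds if and only if $\sum_i|G_i(z,T)|=O(T^{1/(2d)})$ as $T\to\infty$, which is again definable.

$(2)$ The last proof shows that $m$ is a limit in $M_p$ of elements of $\mathcal A$. This algebra is stable under composition with smooth functions on $\mathbb C=\R^2$. Hence the spectrum in $M_p$ of an element of $\mathcal A$ is its essential range. In a commutative Banach algebra the spectrum is continuous for the Hausdorff distance, and the essential range is continuous for the $L^\infty$ norm. So the spectrum of $m$ in $M_p$ is its essential range. It is also the spectrum of $T_m$ on $L^p$, because the inverse of an operator commuting with translations commutes with them too. \qed

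\end{document}
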